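# Surfaces with finite cyclic knot group: a complete topological classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim and Ruberman proved that a knot surgery preserving a finite cyclic knot group does not change the topological type of a surface. We classify all surfaces with finite cyclic knot group, up to topological isotopy, in every closed simply connected 4-manifold. Outside an explicit extremal case, the genus and the homology class determine the surface. In the extremal case, isotopy classes correspond bijectively to the classes in a genus of lattices.

## 1. Introduction

Let $X$ be a closed, oriented, simply connected topological 4-manifold. Put $L=H_2(X;\mathbb Z)$, and let $x\in L$ be a nonzero class of divisibility $d$. Surfaces are closed, connected, oriented and locally flat. A surface representing $x$ is *simple* if its complement has abelian fundamental group. This group is then $\mathbb Z/d$, generated by a meridian.

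Let $\mathcal S(x,g)$ be the set of ambient isotopy classes of simple genus $g$ surfaces representing $x$. Put
$$n=b_2(X)+2g,\qquad \sigma_j=\sigma(X)-\frac{2j(d-j)}{d^2}\,x^2\quad(0\le j<d).$$
Lee and Wilczyński [LW1–3] proved that $\mathcal S(x,g)\neq\emptyset$ if and only if $n\ge\max_j|\sigma_j|$, with an additional Kirby–Siebenmann condition for characteristic spheres.

### Previous uniqueness results

* Kim and Ruberman [KR] proved that two simple surfaces related by a knot surgery are topologically equivalent. For rim and annulus rim surgeries they obtained isotopy.
* Boyer [Bo] proved uniqueness for $d=1$.
* Simple spheres are determined up to equivalence by the pointed equivariant form of the $d$-fold branched cover [LW1, LW2]. They are unique up to isotopy if $b_2>\max|\sigma_j|$ and a further condition holds, such as $b_2>6$ [LW2] or $b_2>|\sigma(X)|+2$ [HK]. Conway and Orson [CO] settled spheres in $\mathbb{CP}^2$. See [Co] for a survey.
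* Sunukjian [Su, Theorem 7.4] gives uniqueness when $b_2>|\sigma(X)|+2$ and the genus is not minimal. Pencovitch [Pe, Theorem 1.2] proves uniqueness up to equivalence when $g>0$, $b_2>|\sigma(X)|+2$ and $n-2\ge\max|\sigma_j|$, and also treats surfaces with boundary.
* Conway and Kasprowski [CK] give algebraic criteria for extending a boundary homeomorphism over the exteriors.

For $d>1$, these uniqueness theorems leave open the case $n=\max|\sigma_j|$. Apart from spheres in $\mathbb{CP}^2$, they also leave open all definite manifolds.

### The new results

Call $(x,g)$ **exceptional** if
$$d\text{ is even or }d=3,\qquad\text{and}\qquad n=|\sigma_{\lfloor d/2\rfloor}|.$$

For $q\mid d$, the **marked lattice** $H_q(\Sigma)$ is the second homology of the $q$-fold branched cover, with its intersection form, its deck transformation, and its projection $p$ to $L$. An abstract marked lattice is a lattice with the same kinds of data. Isomorphisms are equivariant isometries commuting with $p$. Two marked lattices are *locally isomorphic* if they are isomorphic over $\mathbb R$ and over $\mathbb Z_\ell$ for every prime $\ell$.

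**Theorem A.** *Let $\Sigma$ be a simple genus $g$ surface representing $x$.*

1. *If $(x,g)$ is not exceptional, every simple genus $g$ surface representing $x$ is ambiently isotopic to $\Sigma$.*
2. *Suppose $(x,g)$ is exceptional. Put $q=2$ if $d$ is even and $q=3$ if $d=3$. Then $\Sigma'\mapsto H_q(\Sigma')$ is a bijection from $\mathcal S(x,g)$ to the set of isomorphism classes of marked lattices locally isomorphic to $H_q(\Sigma)$.*

There is no restriction on the intersection form or the genus. In particular, uniqueness always holds for odd $d\ne3$. The next result shows that it can fail in the exceptional case.

**Corollary B.** *Let $X=\mathbb{CP}^2$.*

1. *Every simple surface of degree $d\geq1$ and genus $(d-1)(d-2)/2$ is topologically isotopic to a smooth algebraic curve.*
2. *Simple surfaces of positive degree are determined by their degree and genus unless $(d,g)=(2k,k^2-1)$ with $k\ge3$.*
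3. *For $(d,g)=(2k,k^2-1)$, isotopy classes correspond bijectively to isometry classes of even positive definite lattices of rank $2k^2-1$ and determinant $2$. There are exactly four classes for $(d,g)=(6,8)$, and the number tends to infinity with $k$.*

Theorem A contains the main theorem of [KR], with $X$ simply connected as in their proof. Indeed, a cyclic knot surgery gives a homotopy equivalence of exteriors rel boundary [KR, Lemma 2.3]. After identifying the ambient manifolds by Freedman's theorem, this induces an isomorphism of marked lattices. We do not treat $x=0$, for which see [CP].

**Method.** Stabilizing and then cancelling with geometrically realized transvections is the strategy of Hambleton and Kreck [HK]. Arithmetic methods in this problem go back to Lee and Wilczyński. The main new step is Lemma 4.1, where a rim torus and a dual disc replace the hyperbolic summand of $L$ used in earlier work. Together with Lemma 3.1(c), this lets strong approximation produce homeomorphisms. The exceptional case also uses the Hopf band trick of [HY]; compare [LL].

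## 2. Preliminaries

We use the following results.

**(F)** Topological transversality, existence and uniqueness of normal bundles of surfaces, and handle decompositions of 5-manifolds [FQ]. For finite fundamental groups we use the 5-dimensional $s$-cobordism theorem and the sphere embedding theorem [FQ, PRT]. The latter represents one member of a hyperbolic pair in $\pi_2$ of an oriented 4-manifold by a framed embedded sphere with a geometric dual. We also use Freedman's theorem: isometries between closed simply connected 4-manifolds with equal Kirby–Siebenmann invariants are induced by homeomorphisms.

**(PQ)** An orientation-preserving homeomorphism of $X$ inducing the identity on $L$ is isotopic to the identity [Per, Qu, GGHKP].

**(W)** The group $\mathrm{Wh}(\mathbb Z/m)$ is free abelian with trivial involution [Ol], and $L_5^s(\mathbb Z[\mathbb Z/m])=0$ [HT].

**(SA)** Let $V$ be a nondegenerate hermitian space over $\mathbb Q(\zeta_m)$ that is indefinite at some real place. Assume $\dim V\ge2$ if $m\ge3$, and $\dim V\geq3$ if $m=2$. Call an isometry *special* if it has determinant 1 and, when $m=2$, spinor norm 1. Then the special isometries are dense in the restricted product of the groups of special isometries of $V\otimes\mathbb Q_\ell$ [PR, Theorem 7.12; OM, 104:4]. For $m=2$, every rational square class is the spinor norm of a rotation [OM, 101:8].

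### Branched covers

Let $Z$ be the exterior of a simple surface $\Sigma$. The pair $(Z,\partial Z)$ is 1-connected, and $\chi(Z)=n$. The group $H_2(Z)$ is an extension of $x^\perp$ by the group $H_1(\Sigma)$ of rim tori.

For $m\mid d$, the $m$-fold branched cover $X_m$ is simply connected. Thus $H_m=H_2(X_m)$ carries a unimodular hermitian form
$$\lambda(y,y')=\sum_k (y\cdot t^ky')\,t^k\ \in\ \Lambda_m=\mathbb Z[t]/(t^m-1).$$
The projections between covers preserve these forms after reducing coefficients. We have $H_m\otimes\mathbb Q=\bigoplus_{k\mid m}V_k$, where $V_1=L\otimes\mathbb Q$. For $k>1$, the space $V_k$ is hermitian of dimension $n$ over $\mathbb Q(\zeta_k)$. Its signatures are the $\sigma_{jd/k}$ with $(j,k)=1$ [Ro, LW3].

Call $y\in H_m$ **even** if $p(y)\cdot x=0$ and $p(y)^2$ is even. Even vectors form a submodule $H_m^{ev}$.

The second homology of the unbranched cover of $Z$ has image $p^{-1}(x^\perp)$ in $H_m$. It consists of spherical classes, since cyclic groups have $H_2=0$. Hence $H_m^{ev}$ is the image of $\ker(w_2\colon\pi_2Z\to\mathbb Z/2)$. In particular, $H_d^{ev}\to H_m^{ev}$ is onto. By the self-intersection formula, an even vector has $\lambda(y,y)=a+\bar a$ for some $a$.

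Every skew element of $\Lambda_m$ has the form $b-\bar b$. Consequently:

**(2.1)** If $y\in H_d^{ev}$ maps to $y'\in H_m$ and $\lambda(y',y')=a'+\bar a'$, then $a'$ has a lift $a\in\Lambda_d$ with $\lambda(y,y)=a+\bar a$.

The map $p$ is onto. Its image contains $x^\perp$. Since $\widetilde Z$ is simply connected, some $y\in H_d$ meets the branch surface algebraically once, and then $p(y)\cdot x=d$.

## 3. Stable homeomorphisms

Write $X^{(r)}=X\#r(S^2\times S^2)$, with sums taken away from the surfaces. Then $H_m^{(r)}=H_m\perp\mathbb H^r$, with standard hyperbolic pairs $e_i,f_i$.

Homeomorphisms of pairs preserve both orientations, and may be assumed to respect normal bundles. They act on $H_m^{(r)}$ through a chosen lift. After an isotopy, that lift fixes a chosen ball away from the branch set. The homeomorphism can therefore be stabilized so that it acts trivially on the new summands.

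An isometry $\theta$ of $H_m^{(r)}$ is **realizable** if some stabilization $\theta\perp1$ is induced by a self-homeomorphism of $(X^{(r+s)},\Sigma)$. Realizable isometries form a group.

Let $(e,f)$ be a standard pair, in either order. For an even vector $v\perp e,f$ and an element $a$ with $a+\bar a=\lambda(v,v)$, define the **transvection**
$$E(e,v,a)(y)=y+\lambda(y,e)v-\lambda(y,v)e-a\lambda(y,e)e .$$

**Lemma 3.1.** *The following isometries of $N=H_m^{(r)}$ are realizable.*

*(a) Every transvection.*

*(b) Every isometry of $\mathbb H^r$, extended by the identity.*

*(c) Every map $\theta_J=1+JBJ^*$, where $J\colon\Lambda_m^s\to N$ has even image, $J^*$ is its adjoint, and $B$ is a matrix over $\Lambda_m$ with*
$$B+B^*+B^*J^*JB=0.\tag{3.1}$$

*Proof.* (a) Lift $v$ to $\pi_2$ of the exterior, and lift $a$ by (2.1). Cappell and Shaneson [CS, Theorem 1.5] show that a transvection of $\pi_2$ with $w_2(v)=0$ is stably induced by a diffeomorphism supported in the interior. This applies topologically by smoothing away from a point; see also [HK, §2].

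The induced isometry agrees with $E(e,v,a)$ on each $V_k$ with $k>1$, on $x^\perp$, and on $x$. This suffices if $x^2\ne0$. If $x^2=0$, an isometry of $V_1$ fixing $x^\perp$ has the form $l\mapsto l+c(l\cdot x)x$, and preservation of squares forces $c=0$.

(b) The Whitehead torsion $\tau$ of the isometry satisfies $\tau+\bar\tau=0$, so it vanishes by (W). By the definition of $L_5^s$ [Wa, §6], the isometry is stably a product of transvections, interchanges $e_i\leftrightarrow f_i$, and maps $(e_i,f_i)\mapsto\pm t^k(e_i,f_i)$. The last two types come from symmetries of $S^2\times S^2$ and from dragging a summand around a meridian.

(c) Equation (3.1) makes $\theta_J$ an isometry. Let $y_1,\dots,y_s$ be the images under $J$ of the basis vectors. Add $s$ new standard pairs, here called $e_i,f_i$. Let $J_1$ send the basis to the vectors $y_i+e_i$, so that $J_1^*J_1=J^*J$.

A product $\eta$ of transvections $E(f_i,-y_i,a_i)$ carries the image of $J_1$ into the new $\mathbb H^s$. So $\eta\theta_{J_1}\eta^{-1}=\theta_{\eta J_1}$ is realizable by (b), and hence so is $\theta_{J_1}$.

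The isometry $\kappa=\theta_J^{-1}\theta_{J_1}$ preserves even vectors, fixes the $e_i$, and is the identity on $N$ modulo the $e_i$. Therefore $\kappa f_1=f_1+v-ae_1$, with $v$ even and orthogonal to $f_1$ and all the $e_i$. Composing with $E(e_1,v,a)^{-1}$ keeps these properties and fixes $f_1$. Repeating this for each $f_i$ reduces $\kappa$ to the identity. ∎

The next statement is essentially known; compare [LW1, Su, Pe]. We follow Sunukjian's surgery idea, keeping track of $H_2$.

**Proposition 3.2.** *If $\Sigma_0,\Sigma_1$ are simple genus $g$ surfaces representing $x$, then for some $r$ there is a homeomorphism $(X^{(r)},\Sigma_0)\to(X^{(r)},\Sigma_1)$ inducing the identity on $H_2(X^{(r)})$.*

*Proof.* Let $\xi$ be the complex line bundle dual to $x$. Transversality gives a connected oriented cobordism $C\subset W=X\times I$ between the surfaces, with normal bundle $\xi|_C$. We modify $(W,C)$, keeping $W$ simply connected. We also keep a homomorphism $\rho\colon H_2(W)\to L$ that is the identity on both ends and satisfies
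$$w_2(y)\equiv\rho(y)^2\pmod 2,\qquad C\cdot y=x\cdot\rho(y).\tag{3.2}$$

A nullhomotopy $\Delta$ in $X\times I$ of a knot $\gamma\subset C$ trivializes $\xi|_\gamma$. It also gives a spin structure on $TC|_\gamma=(TW-\xi)|_\gamma$. Call a framing of $\gamma$ in $C$ *adapted* to $\Delta$ if that spin structure extends over the trace of the surgery. An adapted framing and the trivialization of $\xi$ define a surgery on the pair $(W,C)$. The new sphere formed from $\Delta$ has $w_2=0$ and zero intersection with the new $C$. So (3.2) persists if $\rho$ is zero on this sphere.

Adapted surgeries on a link can turn $C$ into a product. If $x$ is not characteristic, every framing is adapted to some $\Delta$, because changing $\Delta$ by $l\in\pi_2X$ changes the spin structure by $l^2+l\cdot x$. We then use $\Omega_3^{SO}=0$. If $x$ is characteristic, $TW-\xi$ is spin, and hence so is $C$. Its two ends have equal genus and Arf invariant, so they are spin diffeomorphic. We then use $\Omega_3^{Spin}=0$. In each case the resulting cobordism rel boundary from $C$ to a product can be taken to have only 2-handles.

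By (3.2), the exterior $W_0$ of $C$ has $H_1=\mathbb Z/d$. Kill the commutator subgroup of $\pi_1W_0$ by surgery on finitely many circles. Each circle bounds a singular disc in $W$ with zero algebraic intersection with $C$. Framing it by that disc preserves (3.2).

Both ends of $W_0$ now include by $\pi_1$-isomorphisms. After handle trading, $W_0$ has only 2- and 3-handles, and the 2-handles are attached along nullhomotopic circles. A nullhomotopy completes each core to a sphere $y_i$ with $\rho(y_i)\in x^\perp$. Since $\pi_2Z_0\to x^\perp$ is onto, we can choose it so that $\rho(y_i)=0$. Then $w_2(y_i)=0$.

The middle level is therefore $(X^{(r)},\Sigma_0)$, with $\rho$ the standard projection to $L$. The same argument from the other end identifies it with $(X^{(r)},\Sigma_1)$. The resulting homeomorphism commutes with the projections to $L$. It thus preserves $\mathbb H^r$ and is the identity on $L$. Correct it on $\mathbb H^r$ using Lemma 3.1(b) with $m=1$. ∎

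**Lemma 3.3.** *Suppose a homeomorphism $\Phi$ as in Proposition 3.2 has a lift with $\Phi_*e_i=e_i$ in $H_d^{(r)}$ for all $i$. Then $\Sigma_0$ and $\Sigma_1$ are ambiently isotopic.*

*Proof.* Attach trivial 2-handles to $Z_0\times I$ with belt spheres $e_i$. Then attach 3-handles along the spheres $\Phi^{-1}(f_i)$. The upper end is $Z_1$, and the equivariant intersection matrix is the identity. This is an $s$-cobordism rel boundary, hence a product.

Restoring the normal bundles gives a homeomorphism $(X,\Sigma_0)\to(X,\Sigma_1)$. A class $l\in L$ at the bottom is homologous to $\Phi_*l=l$ at the top, so this homeomorphism induces the identity on $L$. Apply (PQ). ∎

## 4. Cancellation

Define $q$ as in Theorem A in the exceptional case. Also put $q=2$ if $d$ is even and $n\le2$. In all other cases put $q=1$. If $q<d$, then:

**(4.1)** Each $V_m$ with $m\mid d$ and $m\nmid q$ is indefinite at some real place.

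**(4.2)** Either $n\ge3$, or else $n=2$, $x^2=0$ and $q\equiv d\pmod2$.

To see this, suppose first that $x^2=0$. Then $L$ is indefinite and all $|\sigma_j|<n$, so both statements hold.

If $x^2\neq0$, the sequence $\sigma_0,\dots,\sigma_{\lfloor d/2\rfloor}$ is strictly monotone and lies in $[-n,n]$. So $|\sigma_{d/m}|<n$ unless $m=2$ or $m=d=3$. Those two cases are covered by the choice of $q$. If moreover $n\le2$, then $d\ge3$, and
$$4\ge2n\geq|\sigma_{\lfloor d/2\rfloor}-\sigma_0|\ge2\lfloor d/2\rfloor\lceil d/2\rceil\ge4.$$
This forces the exceptional case with $d=3=q$, a contradiction.

Assume $q<d$ until Proposition 4.2. Put $\Lambda=\Lambda_d$, $H=H_d$, $N=H^{(r)}$ and $\mathfrak a=(1-t^q)\Lambda$. Write $y^\flat$ for the image of $y\in N$ in $H_q^{(r)}$. Decompose $N\otimes\mathbb Q=V^\flat\perp V^\sharp$, according to whether or not $m$ divides $q$.

Call $E(e,v,a)$ *small* if $v^\flat=0$ and $a\in\mathfrak a$. Let $\mathcal E$ be the group generated by conjugates of small transvections by products of transvections. Define $\mathcal E_\ell$ in the same way after tensoring with $\mathbb Z_\ell$. These groups act trivially on $V^\flat$. They act by special isometries on the other components, because transvections are unipotent.

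**Lemma 4.1.** *Let $(e_i',f_i')$, $1\le i\le r$, be mutually orthogonal hyperbolic pairs in $N$ with $e_i'^\flat=e_i^\flat$ and $f_i'^\flat=f_i^\flat$. For every prime $\ell$, some element of $\mathcal E_\ell$ takes each $(e_i',f_i')$ to $(e_i,f_i)$.*

*Proof.* The ring $\Lambda\otimes\mathbb Z_\ell$ is a product of rings $R$ with involution. Each is either a complete local ring or a product of two such rings interchanged by the involution. We treat each $R$ separately, and write $\mathfrak r$ for its Jacobson radical. Either $\mathfrak aR=R$ or $\mathfrak aR\subset\mathfrak r$.

**Step 1.** *There are $v\in H^{ev}_R$, $w\in H_R$, $a\in R$ and $b\in\mathfrak aR$ such that*
$$w^\flat=0,\quad \lambda(v,v)=a+\bar a,\quad\lambda(w,w)=b+\bar b,\quad \lambda(v,w)R=\mathfrak aR,\quad ab\in\mathfrak a\mathfrak r.$$

*Case 1: $1-t$ is a unit of $R$.* Then $H_R=H_R^{ev}=H_2(Z;R)$. The homology of $Z$ over the residue fields of $R$ is concentrated in degree 2. So $H_R$ is free of rank $n$, and it is unimodular. The element $\vartheta=(1-t)^{-1}$ satisfies $\vartheta+\bar\vartheta=1$.

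If $\mathfrak aR\subset\mathfrak r$, choose $v,y$ with $\lambda(v,y)=1$. Put $w=(1-t^q)y$, $a=\vartheta\lambda(v,v)$ and $b=\vartheta\lambda(w,w)\in\mathfrak a^2R$.

If $\mathfrak aR=R$, take $(v,w)$ to be a hyperbolic pair and $a=b=0$. By Hensel's lemma it suffices to find such a pair over $R/\mathfrak r$. Rank 2 suffices when the involution there is nontrivial. Otherwise $t\equiv-1$, $\ell$ is odd, $d$ is even and $q$ is odd. Then $n\ge3$ by (4.2), which again suffices.

*Case 2: $1-t\in\mathfrak r$, and $g\ge1$ or $x^2=0$.* There is a primitive class $v_0\in H_2(Z)$ of square zero: a rim torus if $g\geq1$, and $x/d$ otherwise. Lift it to $v\in\pi_2Z$. The corresponding $a$ has augmentation zero, so $a\in\mathfrak r$.

By duality, some class in $H_2(Z,\partial Z)$ meets $v_0$ once. Since $(Z,\partial Z)$ is 1-connected, it lifts to a relative cycle $D$ of $(X_d,\Sigma)$. The chain $w=(1-t^q)D$ is an absolute cycle with $w^\flat=0$. Moreover $\lambda(w,v)=(1-t^q)\lambda(D,v)$. Here $\lambda(D,v)$ has augmentation 1, so it is a unit of $R$. Choose $b\in\mathfrak a$ by (2.1).

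*Case 3: $1-t\in\mathfrak r$, $g=0$ and $x^2\ne0$.* Here $b_2\ge3$. We claim there are $v_0\in x^\perp$ and $y_0\in L$, both of even square, with $v_0\cdot y_0$ prime to $\ell$. For odd $\ell$, double a primitive vector of $x^\perp$ and a dual vector.

For $\ell=2$, let $c\in L/2L$ be the characteristic element. Choose $v_0$ modulo 2 in $\{x/d,c\}^\perp\setminus\{0,c\}$. This is possible by dimension if $b_2\ge4$, and because $c^2=1$ if $b_2=3$. It lifts to $x^\perp$, and it pairs nontrivially with some $y_0\in c^\perp$. This proves the claim.

Lift $v_0,y_0$ to $v,y\in H$, and put $w=(1-t^q)y$. Take $b=\lambda(w,w)/2$ for odd $\ell$, and $b=(1-t^q)\lambda(y,y)$ for $\ell=2$. In both cases $b\in\mathfrak a\mathfrak r$.

**Step 2.** *Let $(e,f)$ be a standard pair. For every unit $u\in1+\mathfrak aR$, some $\eta\in\mathcal E_\ell$ has $\lambda(\eta e,f)=u$.*

For $c\in R$ take
$$\eta=E(f,v,a)^{-1}E(e,cw,c\bar cb)E(f,v,a).$$
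Direct calculation gives
$$\lambda(\eta e,f)=1-\bar c\,\lambda(v,w)+c\bar c\,ab.$$
Write $1-u=\lambda(v,w)u_0$ and $ab=\lambda(v,w)\kappa$, with $\kappa\in\mathfrak r$. It suffices to solve $\bar c=u_0+c\bar c\kappa$. Iteration converges to a solution because $R$ is complete.

**Step 3.** By induction on $r$, it suffices to move one pair $(e',f')$ to $(e,f)$. Write $e'=ue+y+u'f$ with $y\perp e,f$. Then $u\in1+\mathfrak aR$, $y^\flat=0$ and $u'\in\mathfrak aR$.

We may assume that $u$ is a unit. This is automatic if $\mathfrak aR\subset\mathfrak r$. Otherwise all transvections over $R$ are small, and there are two possibilities.

* If $R$ is local, the vectors $E(e,y',a')f$ span $N_R$, since $H_R$ contains a hyperbolic pair. One of them pairs with $e'$ to a unit. Apply the inverse of that transvection.
* If $R=R_0\times R_0$, the unitary group is a general linear group over $R_0$. The transvections generate all elementary matrices, and hence act transitively on hyperbolic pairs.

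Now $e'=E(f,u^{-1}y,-u^{-1}u')(ue)$, and this transvection is small. The same observation applies to the vector $\eta e$ of Step 2. So an element of $\mathcal E_\ell$ takes $e'$ to $e$. After that, $f'=f+y'-a'e=E(e,y',a')f$ for a small transvection fixing $e$. Apply its inverse. ∎

**Proposition 4.2.** *Suppose a homeomorphism $\Phi$ as in Proposition 3.2 has a lift with $\Phi_*e_i=e_i$ and $\Phi_*f_i=f_i$ in $H_q^{(r)}$ for all $i$. Then $\Sigma_0$ and $\Sigma_1$ are ambiently isotopic.*

*Proof.* If $q=d$, use Lemma 3.3. Otherwise lift further to the $d$-fold covers and put $N=H_d(\Sigma_1)^{(r)}$.

*There is an integer $k>0$ such that every isometry $\theta$ of $N$ that is trivial on $V^\flat$ and congruent to $1$ modulo $k$ is realizable.* Indeed, $V^\sharp$ is free over the ring $\mathfrak a\otimes\mathbb Q$. Choose a basis in $N\cap V^\sharp\subset N^{ev}$, and let $J\colon\Lambda^s\to N$ be the corresponding map. Then $\theta-1=JBJ^*$ for a unique matrix $B$ over $\mathfrak a\otimes\mathbb Q$. Since $\theta$ is an isometry, $B$ satisfies (3.1). It depends linearly on $\theta-1$, so it has entries in $\mathfrak a$ if $k$ is sufficiently divisible. Apply Lemma 3.1(c).

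Lemma 4.1 gives $\eta_\ell\in\mathcal E_\ell$ taking the pairs $(\Phi_*e_i,\Phi_*f_i)$ to the standard ones. Witt's theorem gives a rational isometry $\eta_0$ doing the same, and trivial on $V^\flat$. By (4.1), (4.2) and (SA), we can adjust $\eta_0$ on the unstabilized spaces $V_m$, $m\nmid q$, to make it special.

The elements $\eta_\ell\eta_0^{-1}$ fix the standard pairs. They therefore form a special adelic isometry of those unstabilized spaces. By (SA), approximate it by a rational special isometry $\gamma$. For a close enough approximation, $\eta=\gamma\eta_0$ preserves $N$ and satisfies
$$\eta\equiv\eta_\ell\pmod k\quad\text{for all }\ell\mid k,\qquad \eta\Phi_*e_i=e_i.$$

There is also an $\eta'\in\mathcal E$ satisfying these congruences. To construct it, approximate the data $(v,a)$ of each transvection in each $\eta_\ell$ by integral data that are close to zero at the other primes dividing $k$. First approximate $v$ by the Chinese remainder theorem. The permitted values of $a$ form a coset of the lattice of skew elements, so $a$ can then be approximated too. For small transvections, work in $\ker\flat$ and $\mathfrak a$, using (2.1).

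Now $\eta'$ and $\eta\eta'^{-1}$ are realizable, hence so is $\eta$. Compose a realization with a stabilization of $\Phi$ and apply Lemma 3.3. ∎

Propositions 3.2 and 4.2 prove Theorem A(1), except when $d$ is even and $n\le2$.

## 5. Double and triple covers

**Proposition 5.1.** *Let $q\in\{2,3\}$ divide $d$. For any $X$ and any simple surface representing $x$, every automorphism of the marked lattice $H_q$ is realizable.*

*Proof.* Put $\mathcal O=\mathbb Z[\zeta_q]$ and $\varpi=1-\zeta_q$. Then $\mathcal O$ is a principal ideal domain, and $\Lambda_q=\mathbb Z\times_{\mathbb F_q}\mathcal O$. Let $h$ be the form on $V_q$. Let $K=\ker p\subset H_q$, and let $P,P'$ be the projections of $H_q,H_q^{ev}$ to $V_q$. Unimodularity of $H_q$ shows that $\mathcal D=\varpi^{-1}K$ is the $h$-dual of $P$. Thus
$$\varpi\mathcal D=K\subset P'\subset P\subset\mathcal D .$$

The Smith exact sequence
$$0=H_3(X)\to H_2(Z,\partial Z;\mathcal O)\xrightarrow{1-t}H_q\xrightarrow{p}L$$
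identifies $\mathcal D$ with $H_2(Z,\partial Z;\mathcal O)$. Since $(Z,\partial Z)$ is 1-connected, it follows that
$$\mathcal D/\varpi\mathcal D=H_2(X,\Sigma;\mathbb F_q),\qquad \mathcal D/P=H_1(\Sigma;\mathbb F_q).\tag{5.1}$$

**Step 1: a finite quotient.** The $\mathbb F_q$-space $U=\mathcal D/P'$ is unchanged by stabilization. For $D\in\mathcal D$, the number $h(D,D)$ is an integer. For $q=3$ this holds because it is rational and lies in $\varpi^{-1}\mathcal O$. For $q=2$ it holds because $\lambda(2D,2D)\in2(1-t)\mathbb Z$.

Hence $s=\varpi h\bmod\varpi$ is an alternating form on $U$. For $q=2$ it has the quadratic refinement $\mu(D)=h(D,D)\bmod2$. Embed $U$ in a nondegenerate space $\widehat U$, symplectic for $q=3$ and quadratic for $q=2$. Let $\Gamma$ be the group of isometries $\gamma$ of $\widehat U$ with $(\gamma-1)\widehat U\subset U$.

An automorphism $\alpha$ of the marked lattice is trivial on $V_1$ and satisfies $(\alpha-1)P\subset K$. So, for a basis $D_i$ of $\mathcal D$,
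$$\alpha(y)=y+\varpi\beta(y),\qquad\beta(y)=\sum\beta_{ij}h(y,D_j)D_i,\qquad\beta_{ij}\in\mathcal O.\tag{5.2}$$
Define $\widehat\alpha(y)=y+\sum\beta_{ij}s(y,D_j)D_i$ on $\widehat U$. This is independent of the basis, and is compatible with composition and stabilization.

Expanding $h(\alpha y,\alpha y')=h(y,y')$ for $y,y'\in P$ gives
$$h(y,\beta y')-h(y',\beta y)+s(\beta y,\beta y')\equiv0\pmod\varpi.$$
For $q=2$ it also gives $h(y,\beta y)+h(\beta y,\beta y)=0$. Every functional on $U$ is the reduction of some $h(y,\cdot)$ with $y\in P$. These identities therefore say that $\widehat\alpha\in\Gamma$.

**Step 2: if $\widehat\alpha=1$, then $\alpha$ is realizable.** Choose the basis $D_i$ and a partition $A\sqcup A'$ of its indices so that $P'$ has basis
$$y_i=\varpi D_i\ \ (i\in A),\qquad y_i=D_i\ \ (i\in A').$$
The hypothesis says that $\varpi\mid\beta_{ij}$ for $i,j\in A$. Hence $\alpha(y)=y+\sum B^-_{ij}h(y,y_j)y_i$, where $B^-$ has entries in $\mathcal O$ and its $A'\times A'$ block is divisible by $\varpi$.

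Lift the $y_i$ to $H_q^{ev}$, choosing the lifts in $K$ for $i\in A$. Let $J$ be the resulting map. Write $J^*J=C+C^*$ with $C$ triangular, and let $C^+,C^-$ be its images over $\mathbb Z$ and $\mathcal O$. Then $C^+$ is supported on $A'\times A'$.

Since $\alpha$ is an isometry, $B^-+(B^-)^*C^-B^-$ is skew-hermitian. Its reduction modulo $\varpi$ is alternating, with zero $A'\times A'$ block. Lift this reduction to an integral skew-symmetric matrix $T$ with zero $A'\times A'$ block, and put
$$B^+=T-T^{\mathsf T}C^+T.$$
The correction term is supported on $A\times A$ and depends only on the $A'\times A$ block of $T$. It follows that $B^+$ and $B^-$ agree over $\mathbb F_q$, and that $B^++(B^+)^{\mathsf T}C^+B^+=T$.

Thus $B=(B^+,B^-)$ is a matrix over $\Lambda_q$ satisfying (3.1). The map $1+JBJ^*$ equals $\alpha$ on $V_q$. It is the identity on $V_1$, because $B^+$ vanishes on $A'\times A'$. Lemma 3.1(c) applies.

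**Step 3: generators of $\Gamma$.** The classical Dieudonné argument shows that $\Gamma$ is generated by the following maps, with $v,v'\in U$.

* (T) The maps $y\mapsto y+s(y,v)v$, where $\mu(v)=1$ if $q=2$.
* (S) For $q=2$, the maps $y\mapsto y+s(y,v)v'+s(y,v')v$, where $\mu(v)=\mu(v')=s(v,v')=0$.

Indeed, suppose $s(y,\gamma y)\ne0$ for some $y$. Then a map (T) with $v=\gamma y-y$, or its inverse, takes $y$ to $\gamma y$ and fixes the fixed space of $\gamma$. So we can enlarge the fixed space.

Suppose instead that $s(y,\gamma y)=0$ for all $y$, and put $Y=\operatorname{im}(\gamma-1)$. For $q=2$, the space $Y$ is totally singular and $\gamma-1$ is an alternating tensor in $Y\otimes Y$. So $\gamma$ is a product of maps (S). For $q=3$, polarization gives $\gamma^2=1$. Then $Y$ is nondegenerate and $\gamma\in\mathrm{Sp}(Y)$, which is generated by maps (T).

**Step 4: membranes.** A *membrane* is an embedded disc meeting $\Sigma$ normally, exactly along its boundary. Its *framing* is its normal Euler number relative to the normal direction of its boundary in $\Sigma$. A lift of a membrane gives a class $D\in\mathcal D$. For $q=2$, intersecting the spheres $(1-t)D$ shows that $h(D,D)$ is the framing and that $s(D,D')\equiv\partial D\cdot\partial D'$.

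After stabilization, every $v\in U$ is represented by a membrane. Using (5.1), lift $v$ to a class in $H_2(X,\Sigma;\mathbb Z)=H_2(Z,\partial Z)$ whose boundary in $\Sigma$ is a simple closed curve, possibly trivial. Its boundary in $\partial Z$ is represented by a push-off of that curve. This push-off is nullhomologous in $Z$, hence nullhomotopic. Since $\pi_2Z\to H_2Z$ is onto, the class is represented by an immersed disc.

Remove each double point by a sum with $S^2\times S^2$ (Norman's trick). Further stabilization changes the framing by any even number. Neither operation changes the class in $U$.

So for (T) we obtain a membrane of framing $-1$, or possibly of framing $0$ if $q=3$. For (S), the boundary classes have zero mod 2 intersection, so they can be represented by disjoint curves. We then obtain two disjoint membranes of framing 0, which we join by an arc in $\Sigma$.

A regular neighbourhood is a 4-ball meeting $\Sigma$ in one of three standard models. Each model has a homeomorphism that is the identity on the boundary of the ball.

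1. *Framing $-1$.* The model is $\{z_1z_2=\epsilon\}$. Its monodromy restricts to the Dehn twist on the annulus.
2. *Framing $0$.* The model is two parallel discs joined by a tube. With its core fixed, the position of the tube is a path in the space $S^2$ of oriented normal 2-planes. A generator of $\pi_2S^2$ gives a loop of such surfaces. Its monodromy is the square of a Dehn twist, since $TS^2$ has Euler number 2.
3. *Two membranes.* The model is three parallel discs, with the middle one tubed to each of the others. Move one tube once around the other. Up to inversion, the monodromy on this pair of pants is $T_{c''}T_c^{-1}T_{c'}^{-1}$, where $c,c'$ bound the membranes and $c''$ is the third boundary curve.

The rational second homology of the branched cover of the ball has a $\mathbb Q(\zeta_q)$-basis given by the lifted membranes. Take the lift of the homeomorphism that is the identity outside the ball. By duality it acts as in (5.2), with the sum running over those membranes. The coefficients $\beta_{ij}\in\mathbb Q(\zeta_q)$ depend only on the model.

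To compute them, place the model on trivial handles added to $\Sigma$, so that the boundary curves of the membranes are independent modulo $q$. The membranes are then part of a basis of $\mathcal D$, so $\beta_{ij}\in\mathcal O$. In the cases we use, the monodromy acts nontrivially on $H_1(\Sigma;\mathbb F_q)$. By (5.1), the $\beta_{ij}$ are not all divisible by $\varpi$.

In the first two models we therefore obtain (T) or its inverse. In the third, $h$ vanishes on the span of the membranes, so the $2\times2$ matrix $\beta$ is skew-symmetric. We obtain (S).

Every element of $\Gamma$ is thus $\widehat\alpha$ for some realizable $\alpha$, after stabilization. Step 2 completes the proof. ∎

## 6. Proof of Theorem A

Let $q$ be as in Section 4. It remains to treat $q\in\{2,3\}$.

### Isomorphic marked lattices give isotopic surfaces

Let $\alpha\colon H_q(\Sigma_0)\to H_q(\Sigma_1)$ be an isomorphism, and take $\Phi$ from Proposition 3.2. Proposition 5.1, applied to $(X^{(r)},\Sigma_1)$, realizes $(\alpha\perp1)\Phi_*^{-1}$. After stabilizing and composing, $\Phi$ induces $\alpha\perp1$. Proposition 4.2 gives the isotopy. The converse is clear.

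### The remaining case of part (1)

Suppose $d$ is even, $n\le2$, and $(x,g)$ is not exceptional. Then $g=0$, $n=2$ and $V_2$ is indefinite. By (5.1), $P=\mathcal D$ is unimodular, and the marked lattice is the fibre product of $L$ and $P$ over an isomorphism $L/2L\cong P/2P$.

The function $h(y,y)\bmod4$ on $L/2L$ is the same for any two surfaces, by Proposition 3.2. The lattice $P$ is either the hyperbolic plane or $\langle1\rangle\perp\langle-1\rangle$. The values on nonzero classes are $(0,0,2)$ and $(1,3,0)$ respectively. So the function determines $P$, and each of its symmetries lifts to $P$. The marked lattices are therefore isomorphic. This completes part (1).

### All the marked lattices are locally isomorphic

By Proposition 3.2 they are stably isomorphic. Over $\mathbb R$, and over $\mathbb Z_\ell$ for $\ell\ne q$, the lattice splits into its invariant part and a unimodular complement, and Witt cancellation applies.

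For $\ell=q$, the ideal $(1-t)$ lies in the radical. Use Step 3 of Lemma 4.1 for this ideal, replacing the element supplied by Step 2 with the isometry
$$\delta_u\colon e\mapsto ue,\quad f\mapsto\bar u^{-1}f .$$

### Every locally isomorphic lattice occurs

Let $H'$ be locally isomorphic to $H_q=H_q(\Sigma)$.

*First, $H'\perp\mathbb H\cong H_q\perp\mathbb H$ as marked lattices.* By the Hasse principle we may regard both as lattices in one rational space. They differ by an adelic isometry $(\gamma_\ell)$ of $V_q^{(1)}$. We may multiply it on the left by rational isometries, and on the right by local automorphisms of the marked lattice.

For $q=2$, first make all determinants 1. Use a rational reflection to correct $\gamma_2$, and then integral local reflections at odd primes.

On $V_q^{(1)}$, the map $\delta_u$ has determinant $u/\bar u$, and for $q=2$ it has spinor norm $u$. It preserves the local marked lattice if $u$ is a unit congruent to 1 modulo $\varpi$. Every finite idele of $\mathbb Q(\zeta_q)$ is the product of a field element and a family of such units, because $\mathcal O$ is principal and $\mathbb F_q^\times=\{\pm1\}$. Using Hilbert's Theorem 90 when $q=3$, we can therefore make all $\gamma_\ell$ special. Now (SA) gives the isomorphism.

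Hence $H_q^{(1)}$ contains a hyperbolic pair $(e',f')$ with orthogonal complement $H'$, which projects to the standard pair of $H_2(X^{(1)})$.

*Next, this pair lifts to a hyperbolic pair in $H_d^{(1)}$.* We may assume $q=2<d$. Work first over a factor $R$ of $\Lambda_d\otimes\mathbb Z_\ell$, with $\ell\mid d$. If $\mathfrak aR=R$, take the standard pair.

Otherwise choose even lifts $\tilde e,\tilde f$, and rescale so that $\lambda(\tilde e,\tilde f)=1$. By (2.1), their squares are $a+\bar a$ and $b+\bar b$ with $a,b\in\mathfrak aR$. Solve $c+a+c\bar cb=0$ in $\mathfrak aR$ by iteration. Then $\tilde e+c\tilde f$ is isotropic. Rescale it to pair to 1 with $\tilde f$, and subtract $b$ times it from $\tilde f$. This gives a local lift.

By Witt's theorem and an adjustment of determinants, the $V^\sharp$-components of these local lifts are images of the standard pair under special isometries. By (SA), there is a rational hyperbolic pair in $V^\sharp$ that is close to them at primes dividing $d$ and integral at all other primes. Together with $(e',f')$ in $V^\flat$, it gives an integral lift.

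*Finally, perform surgery.* The lifted pair consists of even vectors, so it comes from a hyperbolic pair in $\pi_2$ of the exterior. By (F), represent its first member by a framed embedded sphere with a geometric dual, and surger that sphere.

The result is a simple genus $g$ surface in a simply connected manifold $X'$. We have $H_2(X')=L$, the surface represents $x$, and its marked lattice is $H'$. Surgery preserves the Kirby–Siebenmann invariant. So there is a homeomorphism $X'\to X$ inducing the identity on $L$. This completes the proof of Theorem A. ∎

## 7. Proof of Corollary B

In $\mathbb{CP}^2$ we have $n=1+2g$ and $\sigma_j=1-2j(d-j)$. The exceptional pairs $(d,g)$ are $(3,1)$ and $(2k,k^2-1)$. They occur, by [LW3] and the conic. In each case $K$ is even and negative definite. It is the orthogonal complement of the transfer of a line, which has square $q$. So $|\det K|=q$.

For $(3,1)$, the lattice $K$ has rank 6, so it is $-E_6$. There is one conjugacy class of fixed-point-free isometries of order 3 of $E_6$, the class $3A_2$ in its Weyl group. The two gluings to $\langle3\rangle$ are interchanged by $-1_K$. So there is one marked lattice.

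For $(2k,k^2-1)$, the marked lattice is the unique unimodular overlattice of $\langle2\rangle\perp K$. It determines and is determined by $K$, both globally and locally. The even negative definite lattices of rank $2k^2-1$ and absolute determinant 2 form one genus. Indeed, Milgram's formula determines their discriminant form, and this form and the signature determine the genus [Ni]. Theorem A now gives the bijection in (3).

For $k=1,2$, the only positive definite lattices are $A_1$ and $E_7$. For $k=3$ there are four. They are the complements of $E_7$ in the Niemeier lattices with root systems $E_8^3$, $D_{16}E_8$, $D_{10}E_7^2$ and $A_{17}E_7$ [CSl]. For general $k$, adding $A_1$ or $E_7$ to distinct even unimodular lattices gives distinct lattices, by uniqueness of orthogonal decomposition. So the number of classes exceeds one for $k\ge3$ and tends to infinity. This proves (2) and (3).

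Finally, smooth plane curves are simple, and $(2k-1)(k-1)>k^2-1$ for $k\ge3$. So (1) follows from (2). ∎
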